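\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem*{MThm}{Main Theorem}
\newtheorem{Corint}{Corollary}
\renewcommand{\theCorint}{\Alph{Corint}}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Def}[Thm]{Definition}

\newcommand{\Cs}{\mbox{C$^\ast$}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Cu}{Cu}
\DeclareMathOperator{\her}{her}
\DeclareMathOperator{\QT}{QT}
\DeclareMathOperator{\GL}{GL}

\title[A local criterion for stable rank one]{A local criterion for stable rank one and its applications to strict comparison and crossed products}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary~46L05, Secondary~46L35, 46L55}
\keywords{Stable rank one, Cuntz semigroup, strict comparison, crossed products.}
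\begin{document}
\begin{abstract}
We prove that a simple \Cs-algebra has stable rank one exactly when its Cuntz semigroup is weakly cancellative.
The proof rests on a local criterion for stable rank one, obtained by stabilizing an element and then cancelling the added summand in small pieces.

We draw three consequences.
(i) A simple \Cs-algebra with strict comparison, or merely $m$-comparison, has stable rank one or is purely infinite. No divisibility, exactness or nuclearity is assumed.
(ii) A separable simple unital finite non-elementary \Cs-algebra with $m$-comparison is pure.
(iii) Stable rank one passes from a simple unital \Cs-algebra to its crossed product by any outer action of a locally finite group. If the algebra is separable and has finite radius of comparison, the same holds for all amenable groups.
\end{abstract}
\maketitle

\section{Introduction}\label{Sec:intro}
A unital \Cs-algebra has stable rank one, in the sense of Rieffel \cite{Rie}, when its invertible elements are dense.
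The K-groups of such an algebra determine the equivalence of its projections and the homotopy of its unitaries.

Villadsen \cite{Vil99} showed that simple AH-algebras need not have stable rank one.
Still, the property is far more common than classifiability.
Suzuki \cite{Suz} established it for the reduced \Cs-algebras of all minimal almost finite groupoids.
This class contains the non-classifiable crossed products of Giol--Kerr \cite{GK}.
By the recent theorem of Glasner--Liu \cite{GL}, it contains the crossed products of all minimal extensions of free Cantor actions of countable amenable groups.
Suzuki proposed such algebras as a next target for structure theory.
In this paper we ask what is responsible for stable rank one in a general simple \Cs-algebra.

The available sufficient conditions are mostly of two kinds.
Those of the first kind approximate the algebra, or a large part of it, by (sub)homogeneous algebras \cite{EHT}, \cite{AP}, \cite{Suz}, \cite{AL}, \cite{LN}.
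Those of the second kind are regularity assumptions: UHF-stability \cite{Ror91}, $\mathcal Z$-stability \cite{Ror04}, tracial approximate divisibility \cite{FLL}, and strict comparison together with almost divisibility \cite{Lin}.
The common plan goes back to R{\o}rdam \cite{Ror91}.
One starts from a zero divisor, cuts the algebra into many blocks that are small compared with its annihilator, and permutes the blocks so that the element becomes nilpotent.
The cutting requires divisibility in some form.

Our strategy needs no such decomposition.
After a summand has been added, every element is close to an invertible matrix.
By simplicity, the added summand can be taken to be a sum of many copies of one small positive element.
We then remove the copies one at a time, using the annihilator of the zero divisor as working space.
The annihilator is left intact by each step, so the number of copies does not matter.
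The idea of cancelling a small summand repeatedly comes from the cancellation theorems for projective modules of Warfield \cite{War}, Rieffel \cite{Rie2} and Blackadar \cite{Bla}.
We show that it works without projections and that it yields density of the invertibles.
The outcome is a local criterion for stable rank one (Theorem \ref{Thm:crit}), from which we deduce the following.

\begin{MThm}
For a simple non-elementary \Cs-algebra $A$, the following conditions are equivalent.
\begin{enumerate}[\upshape (1)]
\item $A$ has stable rank one.
\item The Cuntz semigroup $\Cu(A)$ is weakly cancellative.
\item For every nonzero $x\in\Cu(A)$ there is a nonzero $y\in\Cu(A)$ such that, for all $z\in\Cu(A)$, the relation $x\leq z+y$ implies $y\leq z$.
\end{enumerate}
\end{MThm}
Elementary \Cs-algebras satisfy both (1) and (2).
Thus, among simple \Cs-algebras, stable rank one is determined by the Cuntz semigroup.
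The implication from (1) to (2) is due to R{\o}rdam--Winter \cite{RW}.
For algebras of real rank zero, its converse follows from the classical fact that cancellation of projections gives stable rank one \cite{BH}.

We now turn to applications. The first concerns comparison. Recall that strict comparison is the case $m=0$ of $m$-comparison.
\begin{Corint}\label{Cor:comp}
Let $A$ be a simple \Cs-algebra with $m$-comparison for some $m\geq 0$.
Then $A$ has stable rank one or is purely infinite.
In particular, every finite simple unital \Cs-algebra with strict comparison has stable rank one.
\end{Corint}
The closest earlier result known to us is Lin's theorem \cite{Lin}, which assumes strict comparison and, in addition, that all the expected rank functions occur.
For the algebras of totally disconnected minimal almost finite groupoids, Suzuki \cite[Remark 4.3]{Suz} derived strict comparison from stable rank one.
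Corollary \ref{Cor:comp} says that the opposite implication always holds for finite simple unital algebras.

Combined with the work of Thiel \cite{Thi} and Antoine--Perera--Robert--Thiel \cite{APRT} on algebras of stable rank one, it shows that comparison forces divisibility.
\begin{Corint}\label{Cor:pure}
Let $A$ be a separable simple unital finite non-elementary \Cs-algebra with $m$-comparison for some $m\geq0$.
Then $A$ is pure, and every strictly positive lower semicontinuous affine function on its quasitrace simplex is a rank.
If $A$ has locally finite nuclear dimension, then it is $\mathcal Z$-stable.
\end{Corint}
The earlier criteria for pureness in \cite{Win} and \cite{APTV} assume a weak form of comparison and also a weak form of divisibility.
For nuclear algebras with strict comparison, Corollaries \ref{Cor:comp} and \ref{Cor:pure} are consequences of the Toms--Winter conjecture (see \cite{STW}), and we make no claim of priority in that case.
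Our proof of stable rank one uses no approximation property of the algebra.

The criterion also applies when comparison fails.
\begin{Corint}\label{Cor:cp}
Let $A$ be a simple unital \Cs-algebra of stable rank one, and let $\alpha$ be an outer action of a discrete group $\Gamma$ on $A$.
Then $A\rtimes_\alpha\Gamma$ has stable rank one in each of the following cases.
\begin{enumerate}[\upshape (1)]
\item $\Gamma$ is locally finite.
\item $\Gamma$ is amenable, and $A$ is separable with finite radius of comparison.
\end{enumerate}
\end{Corint}
Jeong--Osaka--Phillips--Teruya \cite{JOPT} treated such crossed products when $A$ has property (SP).
They obtained cancellation of projections for finite groups, and for $\mathbb Z$ when the action on $\mathrm K_0$ is trivial.
Stable rank one has been obtained under Rokhlin-type properties of the action together with regularity of the coefficient algebra; see \cite{OP}, \cite{Arc}, and the recent paper \cite{ABMPS}.
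In Corollary \ref{Cor:cp} the action is only assumed to be outer.
Part (2) applies, for instance, when $A$ is the crossed product of a minimal homeomorphism of positive finite mean dimension as in \cite{GK}, by \cite{Suz} and \cite{Niu}.
We do not know whether the assumption on the radius of comparison can be removed (Remark \ref{Rem:rc}).

\subsection*{Organization of the paper}
Section \ref{Sec:pre} collects notation and the results that we quote.
Section \ref{Sec:abs} introduces the local condition and gives ways of verifying it.
The criterion, the Main Theorem, and Corollaries \ref{Cor:comp} and \ref{Cor:pure} are proved in Section \ref{Sec:Main}.
Section \ref{Sec:app} contains the proof of Corollary \ref{Cor:cp}.

\section{Preliminaries}\label{Sec:pre}
\subsection*{Notations}
Let $A$ be a \Cs-algebra.
\begin{itemize}
\item $\wt A$ is $A$ itself if $A$ is unital, and the unitization of $A$ otherwise.
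\item $M_{m,n}(A)$ is the space of $m$-by-$n$ matrices over $A$, and $M_n(A)=M_{n,n}(A)$.
\item For $p\in A_+$, we put $\her(p):=\overline{pAp}$ and $L_p:=\overline{Ap}$.
\item A \emph{cutoff function} is a continuous function $\varphi\colon[0,\infty)\to[0,1]$ which vanishes on a neighborhood of $0$.
\item Representations of $\wt A$ are unital. In a representation, matrices over $\wt A$ act on columns of vectors.
\item $\sharp S$ is the number of elements of a finite set $S$.
\end{itemize}

\subsection{Stable rank and unimodular pairs}
A \Cs-algebra $A$ has \emph{stable rank one} if $\GL(\wt A)$ is dense in $\wt A$.
A matrix $x$ over $\wt A$ is left invertible if and only if $x^\ast x$ is invertible, if and only if $x$ is injective in every representation of $\wt A$.
Indeed, a non-invertible positive element is annihilated by some state.
\begin{Def}
Let $h\in A_+$.
A pair $(d,r)\in M_n(\wt A)\times M_{1,n}(\wt A)$ is \emph{$h$-unimodular} if $d^\ast d+r^\ast h^2r$ is invertible.
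Equivalently, in every representation of $\wt A$, the equations $dv=0$ and $hrv=0$ force $v=0$.
\end{Def}

\subsection{The Cuntz semigroup}
Our reference is \cite{GP}.
We write $a\precsim b$ for Cuntz subequivalence, $[a]$ for the class of $a\in (A\otimes\mathbb K)_+$ in $\Cu(A)$, and $\ll$ for compact containment.
Automorphisms of $A$ act on $\Cu(A)$ in the obvious way.
The following facts are standard.
\begin{enumerate}[(C1)]
\item Let $a\in M_n(A)_+$ and $b\in M_m(A)_+$ satisfy $a\precsim b$, and let $\varphi$ be a cutoff function.
Then $\varphi(a)=\sigma^\ast b\sigma$ for some $\sigma\in M_{m,n}(A)$.
In particular $\varphi(a)=\iota^\ast\iota$ with $\iota=b^{1/2}\sigma$.
\item If $z'\ll z\leq x$, there is $x'$ with $z'+x'\leq x\leq z+x'$.
\item Suppose $A$ is simple.
If $y\ll y'$ and $z\neq0$, then $y\leq kz$ for some $k\in\mathbb N$.
Finitely many nonzero elements of $\Cu(A)$ have a nonzero common lower bound $[p]$, with $p$ in any prescribed nonzero hereditary subalgebra of $A$.
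\item Suppose $A$ is simple and non-elementary.
Then every nonzero hereditary subalgebra contains any finite number of pairwise orthogonal nonzero positive elements.
Hence, for $0\neq x\in\Cu(A)$ and automorphisms $\theta_1,\dots,\theta_n$, there is a nonzero $p\in A_+$ with $\sum_i[\theta_i(p)]\ll x$.
\end{enumerate}

The semigroup $\Cu(A)$ is \emph{weakly cancellative} if $x+z\ll y+z$ implies $x\ll y$.
\begin{Thm}[\cite{RW}, Theorem 4.3]\label{Thm:RW}
If $A$ has stable rank one, then $\Cu(A)$ is weakly cancellative.
\end{Thm}
We write $x<_{\mathrm s}y$ if $(k+1)x\leq ky$ for some $k\in\mathbb N$.
The algebra $A$ has \emph{$m$-comparison} if $x\leq y_0+\dots+y_m$ whenever $x<_{\mathrm s}y_i$ for all $i$.
The case $m=0$ is almost unperforation, which is equivalent to strict comparison (see \cite{Ror04}, \cite{GP}).
We call $A$ \emph{pure} if $\Cu(A)$ is almost unperforated and almost divisible \cite{Win}.
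A simple \Cs-algebra is purely infinite exactly when its Cuntz semigroup has only one nonzero element.

\subsection{Ranks}
Let $A$ be simple, unital and stably finite.
Its normalized $2$-quasitraces form a nonempty compact convex set $\QT(A)$.
The \emph{rank} of $x\in\Cu(A)$ is the lower semicontinuous affine function $\widehat x(\tau):=d_\tau(x)$ on $\QT(A)$.
Put
\[\rho(x):=\inf\{\widehat x(\tau):\tau\in\QT(A)\},\]
and write $\rho(a)$ for $\rho([a])$.
The function $\rho$ is superadditive, invariant under automorphisms, and strictly positive on nonzero elements.
By compactness of $\QT(A)$, it preserves suprema of increasing sequences.

The radius of comparison \cite{Tom} is finite if there is $R_0\geq0$ such that $a\precsim b$ for all $a,b\in M_\infty(A)_+$ with $d_\tau(a)+R_0<d_\tau(b)$ for every $\tau\in\QT(A)$.
We use only the following consequence: there is $R>0$ such that
\begin{equation}\label{eq:rc}
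\rho(b)>R\quad\Longrightarrow\quad 1_A\precsim b\qquad(b\in M_\infty(A)_+).
\end{equation}
\begin{Thm}[\cite{Thi}, \cite{APRT}]\label{Thm:ranks}
Let $A$ be a separable simple unital non-elementary \Cs-algebra of stable rank one.
\begin{enumerate}[\upshape (1)]
\item Every lower semicontinuous affine function $\QT(A)\to(0,\infty]$ is the rank of an element of $\Cu(A)$.
\item Any $x,y\in\Cu(A)$ have an infimum $x\wedge y$. Its rank is the largest lower semicontinuous affine function below $\widehat x$ and $\widehat y$.
In particular $\rho(x\wedge y)=\min\{\rho(x),\rho(y)\}$.
\item If $A$ has $m$-comparison for some $m$, then $A$ has strict comparison and is pure.
If moreover $A$ has locally finite nuclear dimension, then $A$ is $\mathcal Z$-stable.
\end{enumerate}
\end{Thm}
This theorem is needed only for Corollary \ref{Cor:pure} and Corollary \ref{Cor:cp} (2).

\subsection{Crossed products}
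An action $\alpha$ of $\Gamma$ is \emph{outer} if $\alpha_g$ is outer for all $g\neq1_\Gamma$.
The canonical unitaries of the crossed product are denoted by $u_g$.
All groups below are amenable, so full and reduced crossed products agree.
\begin{Thm}[\cite{Kis}]\label{Thm:Kis}
Let $\alpha$ be an outer action of an amenable group $\Gamma$ on a simple unital \Cs-algebra $A$.
Then $A\rtimes_\alpha\Gamma$ is simple.
For every nonzero $h\in(A\rtimes_\alpha\Gamma)_+$ there is a nonzero $a\in A_+$ with $a\precsim h$.
\end{Thm}
For the second statement, normalize $h$ so that its conditional expectation $h_0\in A$ has norm one.
Lemma 3.2 of \cite{Kis} gives a positive contraction $x\in A$ with $\|x(h-h_0)x\|<1/4$ and $\|xh_0x\|>3/4$.
Then $a=(xh_0x-1/4)_+$ works.

\section{Absorption of small elements}\label{Sec:abs}
In this section $A$ is an arbitrary \Cs-algebra.
\begin{Def}\label{Def:abs}
Let $h,p\in A_+$.
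We say that $h$ \emph{absorbs} $p$ if, for all $K,r\in L_p$, the pair $(1-K,r)$ is a limit of $h$-unimodular pairs in $\wt A\times\wt A$.
\end{Def}
If $h$ absorbs $p$, then it absorbs every positive element of $\her(p)$.
If $A$ has stable rank one, then every $h$ absorbs every $p$.
\begin{Lem}\label{Lem:ideal}
Suppose $h$ absorbs $p$, and let $K,r\in L_p$.
Then $(1-K,r)$ is a limit of $h$-unimodular pairs $(1-K',r')$ with $K',r'\in L_p$.
\end{Lem}
\begin{proof}
Let $(1-K+s,r+s')$ be $h$-unimodular, where $s,s'\in\wt A$ are small.
Put $K':=(1+s)^{-1}K$ and $r':=r+s'K'$.
These elements lie in $L_p$ and are close to $K$ and $r$.
If $(1-K')v=0$, then $(1-K+s)v=0$ and $r'v=(r+s')v$.
Hence $(1-K',r')$ is $h$-unimodular.
\end{proof}
\begin{Lem}\label{Lem:transfer}
Let $a,h,p\in A_+$ with $a\precsim h$.
If $a_0:=(a-1/2)_+$ absorbs $p$, then so does $h$.
\end{Lem}
\begin{proof}
By (C1), there is $\sigma\in A$ with $a_0\sigma^\ast h\sigma=a_0$.
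Let $K,r\in L_p$.
Take an $a_0$-unimodular pair $(d,\sigma^\ast hr+s)$ with $d$ close to $1-K$ and $s$ small.
Since $a_0\sigma^\ast h(r+\sigma s)=a_0(\sigma^\ast hr+s)$, the pair $(d,r+\sigma s)$ is $h$-unimodular.
\end{proof}
One way to prove absorption is to find a copy of $p$ under $h$ that is almost orthogonal to $r$.
\begin{Lem}\label{Lem:copy}
Let $h,p\in A_+$.
Suppose that for every $r\in L_p$, every cutoff function $\varphi$ and every $\delta>0$, there is $\iota\in\overline{hA}$ with $\iota^\ast\iota=\varphi(p)$ and $\|\iota^\ast r\|\leq\delta$.
Then $h$ absorbs $p$.
\end{Lem}
\begin{proof}
Let $K,r\in L_p$ and $\epsilon>0$.
Choose $\varphi$ with $\|K-K\varphi(p)\|\leq1/2$, and $\delta>0$ with $2\delta\|K\|<\epsilon$.
Take $\iota$ as in the hypothesis. It is a contraction.
We check that $(1-K,r+\epsilon\iota)$ is $h$-unimodular.

Suppose $v=Kv$ and $h(r+\epsilon\iota)v=0$ in some representation.
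The first equation gives $\|v\|\leq2\|K\|\,\|\varphi(p)v\|$.
Since $\iota^\ast\in\overline{Ah}$, the second gives $\epsilon\varphi(p)v=-\iota^\ast rv$.
Thus $\epsilon\|v\|\leq2\delta\|K\|\,\|v\|$, and $v=0$.
\end{proof}
The next lemma estimates how much of $h$ is almost orthogonal to a given element.
\begin{Lem}\label{Lem:room}
Let $h,b\in A_+$ and $\delta>0$.
Then there is $k\in\her(h)_+$ such that $[h]\leq[k]+[b]$, and such that $x^\ast bx\leq\delta^2x^\ast x$ for every row $x$ with entries in $\overline{kA}$.
\end{Lem}
\begin{proof}
Put $y:=h(1-\delta^{-2}b)h$ and $k:=hy_+^2h$, where $y_+$ is the positive part of $y$.
Then $\overline{kA}=\overline{hy_+A}$.
For a row of the form $x=hy_+a$ we have
\[x^\ast(1-\delta^{-2}b)x=a^\ast y_+^3a\geq0,\]
which proves the second claim.
As $y\leq h^2$, we have $y_+^3\leq y_+h^2y_+$, so $[y_+]\leq[k]$.
Finally, $h^2\leq y_++\delta^{-2}hbh$ gives $[h]\leq[y_+]+[b]$.
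\end{proof}
\begin{Lem}\label{Lem:roomsr}
Suppose $A$ has stable rank one.
Let $h,b\in A_+$, $q\in M_n(A)_+$ and $y\in\Cu(A)$ satisfy $[b]\leq y$ and $[q]+y\ll[h]$.
Then for every cutoff function $\varphi$ and every $\delta>0$, there is $\iota\in M_{1,n}(A)$ with entries in $\overline{hA}$ such that $\iota^\ast\iota=\varphi(q)$ and $\|\iota^\ast b^{1/2}\|\leq\delta$.
\end{Lem}
\begin{proof}
Take $k$ from Lemma \ref{Lem:room}.
Then $[q]+y\ll[k]+y$, so $q\precsim k$ by Theorem \ref{Thm:RW}.
Now (C1) gives $\iota$ with entries in $\overline{kA}$.
\end{proof}

\section{Stable rank of simple \Cs-algebras}\label{Sec:Main}
All our results rest on the following criterion.
\begin{Thm}\label{Thm:crit}
A simple \Cs-algebra $A$ has stable rank one if and only if every nonzero $h\in A_+$ absorbs some nonzero $p\in A_+$.
\end{Thm}
\begin{proof}
Only sufficiency needs a proof, and we may assume that $A$ is non-elementary.
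It is enough to approximate a non-invertible element $b\in1+A$ by invertible elements of $\wt A$.
Replacing $b$ by $b^\ast$ if necessary, we may assume that $bb^\ast$ is not invertible.

Fix $0<\eta<1/2$.
Put $\psi(t):=\max\{1-t/\eta,0\}$, and let $\varphi$ be a cutoff function which is $0$ on $[0,\eta]$ and $1$ on $[2\eta,\infty)$.
Set
\[f:=\varphi(b^\ast b),\qquad c:=bf,\qquad e:=\psi(bb^\ast).\]
Then $\|b-c\|\leq\sqrt{2\eta}$, and $e$ is a nonzero positive element of $A$ with $ec=0$.
We will find $X\in\GL(\wt A)$ with $Xf=c$.
This suffices, because $c$ is then the limit of the invertible elements $X(f+\epsilon)$ as $\epsilon\searrow0$.

By (C4) and functional calculus, there are nonzero positive elements $h,h',\ell\in\her(e)$ with
\[h\ell=0,\qquad \ell h'=h'.\]
Note that $hc=h'c=0$.
Choose a nonzero $p\in A_+$ absorbed by $h$.
By (C3), after passing to an element of $\her(p)$, we may assume $p\precsim h'$.

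For $n\geq0$, call $X=(X_{ij})_{0\leq i,j\leq n}\in\GL(M_{n+1}(\wt A))$ \emph{$n$-admissible} if it has the following properties.
\begin{enumerate}[(a)]
\item $X_{ij}-\delta_{ij}\in L_p$ for all $i\geq0$ and $j\geq1$.
\item $X_{00}f=c$, and $X_{i0}f=0$ for $i\geq1$.
\end{enumerate}
Our goal is a $0$-admissible matrix.

\medskip
\noindent\emph{Step 1: an $n$-admissible matrix exists for some $n$.}
Put $\theta(t):=1/\max\{t,\eta\}$ and $y:=\theta(b^\ast b)b^\ast$.
Then $y\in1+A$ and $1-yb=\psi(b^\ast b)$, so $(1-yb)f=0$.
The matrix
\[
\begin{pmatrix}1&0\\-y&1\end{pmatrix}
\begin{pmatrix}b&-1\\1&0\end{pmatrix}
\begin{pmatrix}1&y\\0&1\end{pmatrix}
=\begin{pmatrix}b&K_0\\1-yb&1+K_1\end{pmatrix}
\]
is invertible, and $K_0:=by-1$ and $K_1:=2y-yby-1$ belong to $A$.
By (C3) and (C1), the elements $V^\ast V$, where $V$ is a finite column with entries in $pA$, include an approximate unit of $A$.
So there is such a column $V\in M_{n,1}(A)$ for which
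\[X':=\begin{pmatrix}b&K_0V^\ast V\\1-yb&1+K_1V^\ast V\end{pmatrix}\]
is invertible. Define
\[X:=\begin{pmatrix}b&K_0V^\ast\\V(1-yb)&1_n+VK_1V^\ast\end{pmatrix}.\]
Then $X=1+PQ$ and $X'=1+QP$, where
\[P:=\begin{pmatrix}1&0\\0&V\end{pmatrix},\qquad
Q:=\begin{pmatrix}b-1&K_0V^\ast\\1-yb&K_1V^\ast\end{pmatrix}.\]
Hence $X$ is invertible. Properties (a) and (b) are clear.

\medskip
\noindent\emph{Step 2: if $n\geq1$ and an $n$-admissible matrix exists, then so does an $(n-1)$-admissible matrix.}
Let $X$ be $n$-admissible, and write $X_{nn}=1-K$ and $X_{0n}=r$, so that $K,r\in L_p$.
Small changes of $K$ and $r$ inside $L_p$ preserve admissibility.
By Lemma \ref{Lem:ideal}, we may therefore assume that
\[y_1(1-K)+y_2hr=1\]
for some $y_1,y_2\in\wt A$.
Choose a cutoff function $\chi$ with $\|K-K\chi(p)\|<1$.
Since $p\precsim h'$, there is $w\in\overline{h'A}$ with $w^\ast w=\chi(p)$.
Then
\[w\in L_p,\qquad \ell w=w,\qquad hw=0,\qquad w^\ast c=0.\]

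Denote the rows of a matrix by $R_0,\dots,R_n$.
We perform two row operations on $X$.
The first is
\[R_0\ \longmapsto\ R_0+(w-\ell r)(y_1R_n+y_2hR_0).\]
Because $h(w-\ell r)=0$, this is left multiplication by a matrix $1+N$ with $N^2=0$. So it preserves invertibility.
It preserves (b) because $hc=0$.
In a column $j$ with $1\leq j<n$, it adds an element of $L_p$, since $X_{nj},X_{0j}\in L_p$.
In column $n$, it replaces $r$ by $(1-\ell)r+w\in L_p$.
Thus the new matrix is $n$-admissible.

The second operation is
\[R_n\ \longmapsto\ R_n+Kw^\ast R_0.\]
It preserves invertibility and (a), and it preserves (b) because $w^\ast c=0$.
As $w^\ast(1-\ell)=0$, the $(n,n)$ entry becomes
\[1-K+Kw^\ast\bigl((1-\ell)r+w\bigr)=1-K+K\chi(p),\]
which is invertible.

We may thus assume that $X_{nn}$ is invertible.
The Schur complement
\[\bigl(X_{ij}-X_{in}X_{nn}^{-1}X_{nj}\bigr)_{0\leq i,j<n}\]
is then invertible.
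It satisfies (a) because $X_{nj}\in L_p$ for $1\leq j<n$, and it satisfies (b) because $X_{n0}f=0$.
This proves Step 2 and the theorem.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
The implication from (1) to (2) is Theorem \ref{Thm:RW}.

Assume (2), and let $x\neq0$.
By (C4), there is $y\neq0$ with $2y\ll x$.
If $x\leq z+y$, then $y+y\ll z+y$, and hence $y\leq z$.
So (3) holds.

Assume (3), and let $h\in A_+$ be nonzero.
Take $y$ as in (3) for $x=[h]$, and a nonzero $p\in A_+$ with $[p]\leq y$.
Let $r\in L_p$, a cutoff function $\varphi$ and $\delta>0$ be given.
Note that $[rr^\ast]=[r^\ast r]\leq[p]$.
Lemma \ref{Lem:room} with $b=rr^\ast$ gives $k\in\her(h)_+$ with $[h]\leq[k]+y$.
Hence $p\precsim k$.
By (C1), there is $\iota\in\overline{kA}$ with $\iota^\ast\iota=\varphi(p)$, and $\|\iota^\ast r\|\leq\delta$ by the choice of $k$.
So $h$ absorbs $p$ by Lemma \ref{Lem:copy}, and Theorem \ref{Thm:crit} gives (1).
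\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor:comp}]
We may assume that $A$ is non-elementary.
Let $\infty$ be the largest element of $\Cu(A)$.

Suppose first that some nonzero $y\ll\infty$ satisfies $2y\leq y$.
Then $ny=y$ for all $n\geq1$, so $y=\infty$ by simplicity.
Given $x\neq0$, choose $z\neq0$ with $(m+1)z\leq x$.
By (C3), $(k+1)y=y\leq kz$ for some $k$.
Hence $m$-comparison gives $\infty=y\leq(m+1)z\leq x$, and $A$ is purely infinite.

Now suppose that there is no such $y$.
Let $h\in A_+$ be nonzero.
Choose pairwise orthogonal nonzero $h_0,\dots,h_m\in\her(h)_+$, and then a nonzero $p\in A_+$ such that $y:=[p]$ satisfies $3y\ll[h_i]$ for all $i$.
We verify the hypothesis of Lemma \ref{Lem:copy}.

Let $r\in L_p$, a cutoff function $\varphi$ and $\delta>0$ be given.
Apply Lemma \ref{Lem:room} to $h_i$, $rr^\ast$ and $\delta/(m+1)$ to obtain $k_i\in\her(h_i)_+$.
Then $z_i:=[k_i]$ satisfies $3y\leq z_i+y$.
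By our assumption, $z_i\neq0$. So there is $n\in\mathbb N$ with $y\leq nz_i$ for all $i$.
Induction on $l$ gives $(2l+1)y\leq lz_i+y$ for every $l\in\mathbb N$.
Taking $l=n$, we obtain $(2n+1)y\leq2nz_i$, that is, $y<_{\mathrm s}z_i$.
Now $m$-comparison yields $p\precsim k_0+\dots+k_m$.

By (C1), $\varphi(p)=\iota^\ast\iota$ for some $\iota=\iota_0+\dots+\iota_m$ with $\iota_i\in\overline{k_iA}$.
The $\iota_i$ have orthogonal ranges, so they are contractions. Therefore $\|\iota^\ast r\|\leq\sum_i\|\iota_i^\ast r\|\leq\delta$.
Thus $h$ absorbs $p$, and $A$ has stable rank one by Theorem \ref{Thm:crit}.
\end{proof}

A finite unital \Cs-algebra is not purely infinite.
So Corollary \ref{Cor:pure} follows from Corollary \ref{Cor:comp} and Theorem \ref{Thm:ranks}.

\section{Applications to crossed products}\label{Sec:app}
Throughout this section, $A$ is a simple unital non-elementary \Cs-algebra of stable rank one, $\alpha$ is an action of an amenable group $\Gamma$ on $A$, and $B:=A\rtimes_\alpha\Gamma$.
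We will show that nonzero positive elements of $A$ absorb suitable elements in $B$.
Outerness is not needed until the end.
We begin with finite groups.
\begin{Prop}\label{Prop:finite}
If $\Gamma$ is finite, then every nonzero $h\in A_+$ absorbs, in $B$, some nonzero $p\in A_+$.
\end{Prop}
\begin{proof}
By (C4), there is a nonzero $p\in A_+$ with $[p]+y\ll[h]$ in $\Cu(A)$, where $y:=\sum_{g\in\Gamma}[\alpha_g(p)]$.
Let $r=\sum_gr_gu_g\in\overline{Bp}$.
Then $r_g\in\overline{A\alpha_g(p)}$, so $b:=\sum_gr_gr_g^\ast$ satisfies $[b]\leq y$.
Given a cutoff function $\varphi$ and $\delta>0$, Lemma \ref{Lem:roomsr} provides $\iota\in\overline{hA}$ with $\iota^\ast\iota=\varphi(p)$ and $\|\iota^\ast r_g\|\leq\delta/\sharp\Gamma$ for all $g$.
Then $\|\iota^\ast r\|\leq\delta$, and Lemma \ref{Lem:copy} applies.
\end{proof}

For infinite groups this argument breaks down, because $p$ must be chosen before the support of $r$ is known.
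We will instead restrict the equations $dv=0$ and $hrv=0$ to a F{\o}lner set and solve the resulting finite system over $A$.
This takes three lemmas.
The first supplies the bases of certain towers.
\begin{Lem}\label{Lem:bases}
Suppose $A$ is separable.
Let $h_1,t\in A_+$ be nonzero, and let $\theta_1,\dots,\theta_n$ be automorphisms of $A$.
Then there are $w_1,\dots,w_J\in A_+$ and $0<\eta<1/2$ such that $w_j\precsim t$ for all $j$ and
\[\sum_{i,j}[\theta_i(w_j)]\leq[h_1],\qquad \sum_j\rho\bigl((w_j-\eta)_+\bigr)\geq\frac{\rho(h_1)}{8n}.\]
\end{Lem}
\begin{proof}
Choose $\beta>0$ with $\beta\leq\rho(t)$ and $n\beta\leq\rho(h_1)$.
Put $J:=\lfloor\rho(h_1)/(n\beta)\rfloor$, so that $J\geq\rho(h_1)/(2n\beta)$.

Let $x\in\Cu(A)$ satisfy $\rho(x)\geq\beta$.
By Theorem \ref{Thm:ranks} (1) and (2), there is $z\leq x$ of constant rank $\beta$.
Take $z'\ll z$ with $\rho(z')\geq\beta/2$.
By (C2), there is $x'$ with $z'+x'\leq x$ and $\rho(x')\geq\rho(x)-\beta$.
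Starting from $x=[h_1]$ and repeating this $nJ$ times, we obtain elements $z_{ij}$ $(1\leq i\leq n$, $1\leq j\leq J)$ with $\sum_{i,j}z_{ij}\leq[h_1]$ and $\rho(z_{ij})\geq\beta/2$.

Put $y_j:=[t]\wedge\bigwedge_i\theta_i^{-1}(z_{ij})$.
Then $\rho(y_j)\geq\beta/2$.
Since $y_j\leq[1_A]$, it is the supremum of an increasing sequence of classes of elements of $A_+$.
So there are $w_j\in A_+$ with $[w_j]\leq y_j$ and $\rho(w_j)>\beta/4$.
For small $\eta$ we still have $\rho((w_j-\eta)_+)>\beta/4$ for all $j$.
Finally, $J\beta/4\geq\rho(h_1)/(8n)$.
\end{proof}

The second lemma is where amenability enters.
It combines a Hall-type condition with generic matrices, an idea that we learned from Bartholdi's work on linear cellular automata \cite{Bar}.
\begin{Lem}\label{Lem:Hall}
Let $S\subset\Gamma$ be a finite set containing $1_\Gamma$, and let $M\in\mathbb N$.
Then there is a nonempty finite set $F\subset\Gamma$ with the following property, where $E:=FS$.
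For every nonempty finite $\Omega\subset\Gamma$, there is a complex matrix $c$, with rows indexed by $(\omega',i')\in S\Omega\times\{0,\dots,M\}$ and columns indexed by $(\omega,i)\in\Omega\times\{1,\dots,M\}$, such that
\begin{enumerate}[\upshape (1)]
\item $c_{(\omega',i'),(\omega,i)}=0$ unless $\omega'\omega^{-1}\in S$;
\item for every $\gamma\in\Gamma$, the submatrix $c^\gamma$ formed by the rows with $\omega'\in F^{-1}\gamma$ and the columns with $\omega\in E^{-1}\gamma$ has linearly independent columns.
\end{enumerate}
\end{Lem}
\begin{proof}
Take a finite set $F_0$ with $M\sharp(F_0S)<(M+1)\sharp F_0$.
Choose $F\subset F_0$ which maximizes $(M+1)\sharp F-M\sharp(FS)$.
The maximum is positive, so $F$ is nonempty.
For $U\subset E$, put $N(U):=F\cap US^{-1}$.
Since $(F\setminus N(U))S\subset E\setminus U$, maximality gives
\[M\sharp U\leq(M+1)\sharp N(U).\]

Fix $\Omega$ and $\gamma$.
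Join a column and a row of $c^\gamma$ if $\omega'\omega^{-1}\in S$.
Consider a set of columns of $c^\gamma$, and let $U\subset E$ be the set of the corresponding elements $\gamma\omega^{-1}$.
The set has at most $M\sharp U$ members.
Its neighbors are the rows $(f^{-1}\gamma,i')$ with $f\in N(U)$ and $0\leq i'\leq M$, and there are $(M+1)\sharp N(U)$ of them.
By Hall's marriage theorem, all the columns can be matched to distinct neighboring rows.
So some minor of $c^\gamma$ which uses all the columns is a nonzero polynomial in the entries permitted by (1).
Only finitely many $c^\gamma$ have a column at all, and a generic $c$ satisfies (2).
\end{proof}

The third lemma solves a finite system by one perturbation, which occurs in the system many times.
Fix a finite set $E\subset\Gamma$.
For a matrix $a$ over $A$, write
\[\Delta(a):=\bigoplus_{g\in E}\alpha_g(a).\]
\begin{Lem}\label{Lem:elim}
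Let $q=q_1\oplus\dots\oplus q_J\in M_N(A)_+$, where $q_j\in M_n(A)_+$ and $N=nJ$.
Let $h',h''\in A_+$ satisfy $h'h''=h''$ and
\begin{equation}\label{eq:tiny}
[q_j]+\sum_{g,g'\in E}[\alpha_{g^{-1}g'}(q_j)]\ll[h'']\qquad(1\leq j\leq J).
\end{equation}
Let $\varphi_1,\varphi_2,\varphi_3$ be cutoff functions with $\varphi_1\varphi_2=\varphi_1$ and $\varphi_2\varphi_3=\varphi_2$.
Let $T,K$ be $E$-by-$E$ matrices over $M_N(A)$, and let $Z$ be an $E$-by-$E$ matrix over $M_{1,N}(A)$.
Assume the following.
\begin{enumerate}[\upshape (i)]
\item $T$ is an invertible matrix with complex entries. It commutes with $\Delta(q)$ and is block diagonal with respect to $j$, say $T=T_1\oplus\dots\oplus T_J$.
\item $K\Delta(\varphi_1(q))=K$ and $Z\Delta(\varphi_1(q))=Z$.
\end{enumerate}
Then there are arbitrarily small $a\in M_N(A)$ and $a'\in M_{1,N}(A)$, with $a\varphi_3(q)=a$ and $a'\varphi_3(q)=a'$, such that the system
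\begin{equation}\label{eq:system}
(T+K+\Delta(a))\xi=0,\qquad \Delta(h')(Z+\Delta(a'))\xi=0
\end{equation}
has only the solution $\xi=0$ in every representation of $A$.
\end{Lem}
\begin{proof}
We use induction on $J$, the case $J=0$ being vacuous.
Separate the first block from the others, and write
\[\xi=\begin{pmatrix}\xi_1\\ \xi_2\end{pmatrix},\quad T=\begin{pmatrix}T_1&0\\0&T'\end{pmatrix},\quad
K=\begin{pmatrix}K_{11}&K_{12}\\K_{21}&K_{22}\end{pmatrix},\quad Z=(Z_1,Z_2).\]
Put $\Phi_i:=\Delta(\varphi_i(q_1))$.
Choose $\lambda\in\mathbb C$ with $|\lambda|>\|T_1\|+\|K\|$ such that $T_1$ has no eigenvalue on the ray $-\lambda[0,\infty)$.

We claim that $P_0:=T_1+K_{11}+\lambda\Phi_2$ is left invertible.
Suppose $P_0v=0$.
Multiplying by $\Phi_1$, we get $(T_1+\Phi_1K_{11}+\lambda)\Phi_1v=0$, and so $\Phi_1v=0$.
Hence $K_{11}v=0$ and $(T_1+\lambda\Phi_2)v=0$.
As $T_1$ commutes with $\Phi_2$, the spectrum of $T_1+\lambda\Phi_2$ lies in $\mathrm{sp}(T_1)+\lambda[0,1]$, which does not contain $0$.
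So $v=0$, and the claim follows.

Fix a small $\epsilon>0$.
Let $z_{g,g'}\in M_{1,n}(A)$ be the entries of $Z_1$, and put
\[b:=\sum_{g,g'\in E}\alpha_g^{-1}(z_{g,g'}z_{g,g'}^\ast).\]
By (ii), $[b]\leq\sum_{g,g'}[\alpha_{g^{-1}g'}(q_1)]$.
By \eqref{eq:tiny} and Lemma \ref{Lem:roomsr}, there is $\iota\in M_{1,n}(A)$ with entries in $\overline{h''A}$ such that $\iota^\ast\iota=\varphi_2(q_1)$ and such that all the elements $\alpha_g(\iota)^\ast z_{g,g'}$ are as small as we wish.
We choose them so small that
\[P:=P_0+(\lambda/\epsilon)\Delta(\iota)^\ast Z_1\]
has a left inverse $P^-$.
Note that $\iota^\ast h'=\iota^\ast$ and $\iota\varphi_3(q_1)=\iota$.

We look for $a$ and $a'$ of the form
\[a=\begin{pmatrix}0&-(\lambda/\epsilon)\iota^\ast a_2'\\0&a_2\end{pmatrix},\qquad a'=(\epsilon\iota,\ a_2').\]
Let $\xi$ solve \eqref{eq:system}.
Multiply the second equation by $(\lambda/\epsilon)\Delta(\iota)^\ast$, and add it to the first block row of the first equation.
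The terms containing $a_2'$ cancel, and we obtain
\[\xi_1=Q\xi_2,\qquad\text{where }Q:=-P^-\bigl(K_{12}+(\lambda/\epsilon)\Delta(\iota)^\ast Z_2\bigr).\]
The matrix $Q$ does not depend on $a_2$ or $a_2'$.
Substituting for $\xi_1$, we see that $\xi_2$ solves
\begin{align*}
\bigl(T'+K_{22}+K_{21}Q+\Delta(a_2)\bigr)\xi_2&=0,\\
\Delta(h')\bigl(Z_2+(Z_1+\epsilon\Delta(\iota))Q+\Delta(a_2')\bigr)\xi_2&=0.
\end{align*}
This is a system of the same form for $q':=q_2\oplus\dots\oplus q_J$.
Condition (ii) holds for it, since $Q\Delta(\varphi_1(q'))=Q$.
By induction, there are arbitrarily small $a_2$ and $a_2'$, fixed under right multiplication by $\varphi_3(q')$, which force $\xi_2=0$.
Then $\xi_1=0$ as well.
\end{proof}

We can now treat general amenable groups.
\begin{Prop}\label{Prop:amenable}
Suppose $A$ is separable and has finite radius of comparison.
Then for every nonzero $h\in A_+$, the $h$-unimodular pairs are dense in $B\times B$.
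\end{Prop}
\begin{proof}
It is enough to approximate a pair $(d,r)$ with $d,r\in\sum_{s\in S}Au_s$, where $S\subset\Gamma$ is finite and contains $1_\Gamma$.

\medskip
\noindent\emph{Step 1: the towers.}
Choose orthogonal nonzero positive elements $h_1,h_2\in\overline{hAh}$.
Take $R$ as in \eqref{eq:rc}, and $M\in\mathbb N$ with $M\rho(h_1)>16R$.
Let $F$ and $E=FS$ be given by Lemma \ref{Lem:Hall}.
Choose a nonempty finite set $\Omega\subset\Gamma$ with $(M+1)\sharp(S\Omega\setminus\Omega)\leq\sharp\Omega$, and let $c$ be the corresponding matrix from Lemma \ref{Lem:Hall}.
Put
\[I:=\Omega\times\{1,\dots,M\},\qquad I':=(S\Omega\times\{0,\dots,M\})\setminus I.\]
Then $\sharp I'\leq2\sharp\Omega$.

By (C4), there is $h_3\in A_+$ of norm one such that $q'':=\bigoplus_{s\in S}\alpha_s(h_3)\precsim h_2$.
Put $h'':=(h_3-1/2)_+$.
Again by (C4), there is a nonzero $t\in A_+$ such that the inequality in \eqref{eq:tiny} holds with $\bigoplus_{(\omega,i)\in I}\alpha_\omega(t)$ in place of $q_j$.
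Apply Lemma \ref{Lem:bases} to $h_1$, $t$ and the automorphisms $\alpha_\omega$, $(\omega,i)\in I'$, to obtain $w_1,\dots,w_J$ and $\eta$. Set
\[q_j:=\bigoplus_{(\omega,i)\in I}\alpha_\omega(w_j),\qquad q:=\bigoplus_jq_j\in M_N(A),\qquad
q':=\bigoplus_j\bigoplus_{(\omega,i)\in I'}\alpha_\omega(w_j).\]
Then \eqref{eq:tiny} holds, $q'\oplus q''\precsim h$, and
\[\rho\bigl((q-\eta)_+\bigr)\geq M\sharp\Omega\cdot\frac{\rho(h_1)}{8\sharp I'}>R.\]

Take cutoff functions $\varphi_1,\dots,\varphi_4$ which equal $1$ on $[\eta,\infty)$ and satisfy $\varphi_i\varphi_{i+1}=\varphi_i$.
Put $h':=\varphi_3(h_3)$, so that $h'h''=h''$.
By \eqref{eq:rc} and (C1), there is $V\in M_{N,1}(A)$ with
\[V^\ast V=1,\qquad\varphi_1(q)V=V.\]
By (C1), there are rows $\sigma',\sigma''$ over $A$ with
\[(\sigma',\sigma'')^\ast h\,(\sigma',\sigma'')=\varphi_4(q')\oplus\varphi_4(q'').\]

\medskip
\noindent\emph{Step 2: the perturbation.}
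Let $Y$ be the direct sum of $J$ copies of the matrix $\bigl(c_{(\omega',i'),(\omega,i)}u_{\omega'\omega^{-1}}\bigr)$ over $B$.
Write $Y=\binom{Y_0}{Y_1}$, where $Y_0\in M_N(B)$ consists of the rows from $I$ and $Y_1$ of the rows from $I'$.
Let $U$ be the column $(u_s)_{s\in S}$.
For $\epsilon>0$, $a\in M_N(A)$ and $a'\in M_{1,N}(A)$, define
\begin{align*}
\mathbf d&:=1_N+V(d-1)V^\ast+Y_0(\epsilon+a),\\
\mathbf r&:=rV^\ast+\sigma'Y_1(\epsilon+a)+\sigma''Ua'.
\end{align*}
We will show that $(\mathbf d,\mathbf r)$ is $h$-unimodular for suitable, arbitrarily small $\epsilon$, $a$ and $a'$.

Suppose $\mathbf dv=0$ and $h\mathbf rv=0$ in a representation of $B$.
Put
\[C:=\begin{pmatrix}1_N\\0\end{pmatrix},\qquad
X:=\begin{pmatrix}V(d-1)V^\ast\\ \sigma'^\ast hrV^\ast\end{pmatrix},\qquad X':=\sigma''^\ast hrV^\ast.\]
Multiply the equation $\mathbf dv=0$ by $\varphi_3(q)$, and the equation $h\mathbf rv=0$ by $\varphi_3(q')\sigma'^\ast$ and by $\varphi_3(q'')\sigma''^\ast$. This gives
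\begin{align}
\varphi_3(q\oplus q')\bigl(C+X+Y(\epsilon+a)\bigr)v&=0,\label{eq:main}\\
\varphi_3(q'')(X'+Ua')v&=0.\label{eq:extra}
\end{align}
The matrices $C,X,X',Y,U$ have Fourier support in $S$. Moreover $X\varphi_1(q)=X$ and $X'\varphi_1(q)=X'$.

\medskip
\noindent\emph{Step 3: restriction to $F$.}
Let $x=\sum_{s\in S}x_su_s$, where the $x_s$ are matrices over $A$.
Denote by $x^\flat$ the $F$-by-$E$ block matrix whose $(f,fs)$ block is $\alpha_f(x_s)$ and whose other blocks vanish.
With $\xi:=(u_gv)_{g\in E}$, we have
\[(u_fxv)_{f\in F}=x^\flat\xi.\]
For a matrix $y$ over $A$ we have $(xy)^\flat=x^\flat\Delta(y)$ and $(yx)^\flat=\Delta_F(y)x^\flat$, where $\Delta_F(y):=\bigoplus_{f\in F}\alpha_f(y)$.

The matrices $Y^\flat$ and $C^\flat$ have complex entries.
Their rows are indexed by tuples $(f,j',\omega',i')$ and their columns by tuples $(g,j,\omega,i)$.
An entry can be nonzero only if $j'=j$ and $f\omega'=g\omega$.
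So both matrices are block diagonal, with blocks labelled by $j$ and $\gamma:=f\omega'=g\omega$.
The $(j,\gamma)$ block of $Y^\flat$ is $c^\gamma$.
By Lemma \ref{Lem:Hall}, $Y^\flat$ has a complex left inverse $L$ with the same block structure.

On the $(j,\gamma)$ block, both $\Delta(q)$ and $\Delta_F(q\oplus q')$ equal $\alpha_\gamma(w_j)$ times an identity matrix.
Hence $L\Delta_F(\varphi_3(q\oplus q'))=\Delta(\varphi_3(q))L$, and $LC^\flat$ commutes with $\Delta(q)$.
Choose a small $\epsilon>0$ such that $\epsilon\|Y_0\|<1$ and $T:=LC^\flat+\epsilon$ is invertible.
Put $K:=LX^\flat$.
Applying $u_f$, $f\in F$, to \eqref{eq:main} and then multiplying by $L$, we obtain
\begin{equation}\label{eq:cut}
\Delta(\varphi_3(q))\bigl(T+K+\Delta(a)\bigr)\xi=0.
\end{equation}

For each $g\in E$, fix $f\in F$ and $s\in S$ with $g=fs$.
Let the $g$-th row of $Z$ be the row of $(X')^\flat$ indexed by $(f,s)$.
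Applying $u_f$ to the $s$-th row of \eqref{eq:extra}, for each such pair, we obtain
\begin{equation}\label{eq:cut2}
\Delta(h')\bigl(Z+\Delta(a')\bigr)\xi=0.
\end{equation}
The matrices $T,K,Z$ do not depend on $a$, $a'$ or the representation, and they satisfy (i) and (ii) of Lemma \ref{Lem:elim}.
We take $a$ and $a'$ from that lemma.

Put $\zeta:=T^{-1}(T+K+\Delta(a))\xi$.
By \eqref{eq:cut}, $\Delta(\varphi_3(q))\zeta=0$.
So $\zeta$ is annihilated by $K$, $Z$, $\Delta(a)$ and $\Delta(a')$.
Together with \eqref{eq:cut2}, this shows that $\xi-\zeta$ solves \eqref{eq:system}.
Hence $\xi=\zeta$, and therefore $\varphi_3(q)v=0$.
It follows that $V^\ast v=0$ and $av=0$.
Then $0=\mathbf dv=(1+\epsilon Y_0)v$, and $v=0$.
Thus $(\mathbf d,\mathbf r)$ is $h$-unimodular.

\medskip
\noindent\emph{Step 4: return to $B$.}
We have found $h$-unimodular pairs $(\mathbf d,\mathbf r)$ arbitrarily close to $(1_N+V(d-1)V^\ast,\ rV^\ast)$.
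Put $\Pi:=1_N-VV^\ast$.
Then $\Pi\mathbf d\Pi$ is close to $\Pi$, and $\Pi\mathbf dV$ is close to $0$.
With the inverse taken in $\Pi M_N(B)\Pi$, define
\[W:=V-(\Pi\mathbf d\Pi)^{-1}\Pi\mathbf dV,\qquad d':=V^\ast\mathbf dW,\qquad r':=\mathbf rW.\]
The pair $(d',r')$ is close to $(d,r)$.
We have $\Pi\mathbf dW=0$, so $\mathbf dW=Vd'$.
If $d'v=0$ and $hr'v=0$, then $Wv=0$ by $h$-unimodularity of $(\mathbf d,\mathbf r)$. Hence $v=V^\ast Wv=0$.
So $(d',r')$ is $h$-unimodular.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor:cp}]
We may assume that $\Gamma$ is nontrivial. Then $A$ has an outer automorphism, so it is non-elementary.
In case (1), the crossed product is the inductive limit of the crossed products by the finite subgroups of $\Gamma$.
Stable rank one passes to inductive limits, so we may assume in this case that $\Gamma$ is finite.

By Theorem \ref{Thm:Kis}, $B$ is simple.
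Given a nonzero $h\in B_+$, the same theorem provides $a\in A_+$ of norm one with $a\precsim h$.
The element $(a-1/2)_+$ absorbs a nonzero positive element of $B$. This follows from Proposition \ref{Prop:finite} in case (1) and from Proposition \ref{Prop:amenable} in case (2).
By Lemma \ref{Lem:transfer}, so does $h$.
Theorem \ref{Thm:crit} now shows that $B$ has stable rank one.
\end{proof}

\begin{Rem}\label{Rem:rc}
Finiteness of the radius of comparison was used only to obtain the isometry $V$, with the number $M$ of towers fixed before the set $\Omega$.
Without this assumption, we do not know whether Corollary \ref{Cor:cp} (2) holds, even for $\Gamma=\mathbb Z$.
\end{Rem}

\begin{thebibliography}{99}
\bibitem{AL} M.~Alboiu, J.~Lutley, \emph{The stable rank of diagonal ASH algebras and crossed products by minimal homeomorphisms}, M{\"u}nster J. Math. 15 (2022).
\bibitem{APRT} R.~Antoine, F.~Perera, L.~Robert, H.~Thiel, \emph{\Cs-algebras of stable rank one and their Cuntz semigroups}, Duke Math. J. 171 (2022).
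\bibitem{APTV} R.~Antoine, F.~Perera, H.~Thiel, E.~Vilalta, \emph{Pure \Cs-algebras}, arXiv:2406.11052.
\bibitem{Arc} D.~Archey, \emph{Crossed product \Cs-algebras by finite group actions with the tracial Rokhlin property}, Rocky Mountain J. Math. 41 (2011).
\bibitem{ABMPS} D.~Archey, J.~Buck, J.~Mohammadkarimi, N.~C.~Phillips, A.~Seth, \emph{Pureness of certain crossed product \Cs-algebras}, arXiv:2604.10080.
\bibitem{AP} D.~Archey, N.~C.~Phillips, \emph{Permanence of stable rank one for centrally large subalgebras and crossed products by minimal homeomorphisms}, J. Operator Theory 83 (2020).
\bibitem{Bar} L.~Bartholdi, \emph{Amenability of groups is characterized by Myhill's theorem} (with an appendix by D.~Kielak), J. Eur. Math. Soc. 21 (2019).
\bibitem{Bla} B.~Blackadar, \emph{A stable cancellation theorem for simple \Cs-algebras}, Proc. London Math. Soc. (3) 47 (1983).
\bibitem{BH} B.~Blackadar, D.~Handelman, \emph{Dimension functions and traces on \Cs-algebras}, J. Funct. Anal. 45 (1982).
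\bibitem{EHT} G.~A.~Elliott, T.~M.~Ho, A.~S.~Toms, \emph{A class of simple \Cs-algebras with stable rank one}, J. Funct. Anal. 256 (2009).
\bibitem{FLL} X.~Fu, K.~Li, H.~Lin, \emph{Tracial approximate divisibility and stable rank one}, J. London Math. Soc. (2) 106 (2022).
\bibitem{GP} E.~Gardella, F.~Perera, \emph{The modern theory of Cuntz semigroups of \Cs-algebras}, arXiv:2212.02290.
\bibitem{GK} J.~Giol, D.~Kerr, \emph{Subshifts and perforation}, J. Reine Angew. Math. 639 (2010).
\bibitem{GL} E.~Glasner, C.~Liu, \emph{Comparison and almost finiteness for actions of amenable groups}, arXiv:2609.23702.
\bibitem{JOPT} J.~A.~Jeong, H.~Osaka, N.~C.~Phillips, T.~Teruya, \emph{Cancellation for inclusions of \Cs-algebras of finite depth}, Indiana Univ. Math. J. 58 (2009).
\bibitem{Kis} A.~Kishimoto, \emph{Outer automorphisms and reduced crossed products of simple \Cs-algebras}, Comm. Math. Phys. 81 (1981).
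\bibitem{LN} C.~G.~Li, Z.~Niu, \emph{Stable rank of $\mathrm C(X)\rtimes\Gamma$}, arXiv:2008.03361.
\bibitem{Lin} H.~Lin, \emph{Strict comparison and stable rank one}, J. Funct. Anal. 289 (2025).
\bibitem{Niu} Z.~Niu, \emph{Comparison radius and mean topological dimension: $\mathbb Z^d$-actions}, arXiv:1906.09171.
\bibitem{OP} H.~Osaka, N.~C.~Phillips, \emph{Stable and real rank for crossed products by automorphisms with the tracial Rokhlin property}, Ergodic Theory Dynam. Systems 26 (2006).
\bibitem{Rie} M.~A.~Rieffel, \emph{Dimension and stable rank in the K-theory of \Cs-algebras}, Proc. London Math. Soc. (3) 46 (1983).
\bibitem{Rie2} M.~A.~Rieffel, \emph{The cancellation theorem for projective modules over irrational rotation \Cs-algebras}, Proc. London Math. Soc. (3) 47 (1983).
\bibitem{Ror91} M.~R{\o}rdam, \emph{On the structure of simple \Cs-algebras tensored with a UHF-algebra}, J. Funct. Anal. 100 (1991).
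\bibitem{Ror04} M.~R{\o}rdam, \emph{The stable and the real rank of $\mathcal Z$-absorbing \Cs-algebras}, Internat. J. Math. 15 (2004).
\bibitem{RW} M.~R{\o}rdam, W.~Winter, \emph{The Jiang--Su algebra revisited}, J. Reine Angew. Math. 642 (2010).
\bibitem{STW} C.~Schafhauser, A.~Tikuisis, S.~White, \emph{Nuclear \Cs-algebras: 99 problems}, arXiv:2506.10902.
\bibitem{Suz} Y.~Suzuki, \emph{Almost finiteness for general {\'e}tale groupoids and its applications to stable rank of crossed products}, Int. Math. Res. Not. IMRN (2020).
\bibitem{Thi} H.~Thiel, \emph{Ranks of operators in simple \Cs-algebras with stable rank one}, Comm. Math. Phys. 377 (2020).
\bibitem{Tom} A.~S.~Toms, \emph{Flat dimension growth for \Cs-algebras}, J. Funct. Anal. 238 (2006).
\bibitem{Vil99} J.~Villadsen, \emph{On the stable rank of simple \Cs-algebras}, J. Amer. Math. Soc. 12 (1999).
\bibitem{War} R.~B.~Warfield, Jr., \emph{Cancellation of modules and groups and stable range of endomorphism rings}, Pacific J. Math. 91 (1980).
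\bibitem{Win} W.~Winter, \emph{Nuclear dimension and $\mathcal Z$-stability of pure \Cs-algebras}, Invent. Math. 187 (2012).
\end{thebibliography}
\end{document}
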